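# A (k+ε)-competitive k-server algorithm with constant time and memory per request via recursive compression of the work function

Claude

*Autonomous unpublished manuscript*

## Abstract

The work function algorithm was recently shown to be $k$-competitive for the $k$-server problem, but on a general metric space its time and memory grow without bound as requests arrive. Deterministic algorithms with constant time and memory per request have been studied since 1991. For them, the best known ratio is 4 even for two servers. This paper shows that bounded resources entail an arbitrarily small loss. For every $k\ge2$ and $0<\varepsilon\le1$, we give a deterministic algorithm that (i) is $(k+\varepsilon)$-competitive on every metric space, (ii) stores $\mathrm{poly}(k/\varepsilon)$ points, and (iii) uses $(k/\varepsilon)^{O(k)}$ words and worst-case operations per request. These bounds do not depend on the number of requests or on the size or aspect ratio of the space. The algorithm delegates tight clusters of servers to smaller copies of itself and merges compressed records of their work into a table of bounded size. The analysis rests on a theorem showing that the determinant potential of Coester, Koutsoupias and Zbysiński is superadditive under this merge.

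## 1. Introduction

In the $k$-server problem, $k$ servers occupy points of a metric space. Each request must be covered by a server before the next one is revealed, and the cost is the total distance traveled. No deterministic algorithm has competitive ratio below $k$ on a space with more than $k$ points [1]. The work function algorithm (WFA) was proved $(2k-1)$-competitive in [2] and $k$-competitive in the recent preprint [3].

The WFA, however, bases each decision on an optimization over the entire history. A system that runs indefinitely needs a state of fixed size, updated from the previous state and the new request alone. Algorithms that spend a constant number of operations on each request are called *fast* [5, 6]. This leads to the following problem.

**Task 1.** *Serve requests in an arbitrary metric space deterministically, with competitive ratio as close to $k$ as possible. The memory and the time per request must be bounded independently of the space and the request sequence.*

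The first approaches to this task use simple rules that balance the work among the servers. For $k=2$, Irani and Rubinfeld [4] obtained ratio 10, and Chrobak and Larmore [5] obtained ratio 4. For $k=3$, Teia obtained ratio 157 (see [6]). Such rules cannot approach the optimum. For two servers, balancing algorithms have ratio at least $(5+\sqrt7)/2$ [7], and algorithms that remember no points besides their server positions have ratio at least $23/11$ [8]. Double Coverage is fast and $k$-competitive, but requires a line or tree metric [9, 10].

A second approach truncates the history. The WFA with a moving window of requests is not competitive [11]. Periodic restarts preserve competitiveness when distances are bounded above and below [12, 13], but the required history then grows with the ratio of these bounds.

A third approach uses randomization. The Harmonic algorithm is memoryless, and its guarantee in [14] is exponential in $k$. Recent algorithms attain polylogarithmic ratios against oblivious adversaries, in time that depends on the size of a finite metric [15, 16].

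To our knowledge, no fast deterministic algorithm with ratio close to $k$ on general metrics was known for any $k\ge 2$. This paper makes three contributions.

1. We give a fast deterministic $(k+\varepsilon)$-competitive algorithm for all metric spaces (Theorem 1). The infimum of the ratios of such algorithms is therefore exactly $k$. For two and three servers, the bounds 4 and 157 become $2+\varepsilon$ and $3+\varepsilon$.
2. We extend the potential of [3] to compressed histories and prove that it is superadditive when separated local histories are merged (Theorem 2).
3. We show how to compress the history of a moving cluster, even when its requests involve arbitrarily many length scales (Lemma 2).

The potential, and the proof that it pays for a single request, are due to [3]. We reprove these facts in the form we need.

Section 2 fixes the notation and model. Section 3 describes the algorithm, Section 4 bounds its resources, and Section 5 concludes. The proofs are in the appendices.

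## 2. Background

### 2.1. Notation

Let $(M,d)$ be a metric space. Configurations are multisets of points. We write $X+Y$ for multiset union and $jp$ for $j$ copies of $p$. For $|X|=|Y|$, let $D(X,Y)$ be the minimum cost of a perfect matching between them.

Let $W_\sigma(X',X)$ be the least cost of starting at $X'$, serving the sequence $\sigma$, and ending at $X$. Deleting requests cannot increase $W_\sigma$. For the initial configuration $C_0$, the offline optimum is $\mathrm{OPT}=\min_XW_\sigma(C_0,X)$.

### 2.2. Problem formulation

A word holds a real number or a point, which must be an initial position or a past request. Arithmetic operations, comparisons and distance evaluations between stored points take unit time.

We describe the motion of virtual servers, all starting at one point $p\in C_0$. A real server moves to a request only when its virtual counterpart serves that request. By the triangle inequality, it suffices to bound the virtual cost by
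$$(k+\varepsilon)\min_XW_\sigma(kp,X),$$
since the change of starting point adds at most $(k+2)D(C_0,kp)$.

In the analysis we fix a finite request sequence and replace $M$ by the finite set consisting of $p$ and the requests.

## 3. Methodology

The algorithm of this section has the following guarantee.

**Theorem 1.** *Let $k\ge2$ and $0<\varepsilon\le1$. There is a deterministic online algorithm whose cost on every metric space is at most*
$$(k+\varepsilon)\,\mathrm{OPT}+k(k+2)\operatorname{diam}(C_0).$$
*It stores $\mathrm{poly}(k/\varepsilon)$ points and $(k/\varepsilon)^{O(k)}$ numbers, and performs $(k/\varepsilon)^{O(k)}$ operations per request in the worst case.*

**Proof.** See Appendix D for the cost and Section 4 for the resources. ∎

We use the constants
$$\eta=\frac{\varepsilon}{50k^3},\qquad \Gamma=\frac{20k^2}{\eta},\qquad Q=\Big\lceil\frac{34k^2}{\eta}\Big\rceil,$$
$$n_*=2Q^Q+7\Gamma^{6k^2},\qquad t_*=1+\lceil\log_2n_*\rceil,\qquad \delta=\frac{\eta}{16kt_*}.$$

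### 3.1. Representation of the history

The offline problem is an assignment problem in which each request consumes a server and releases one (cf. [9]). We represent compressed histories in the same form.

A *scheme* $\tau$ of order $j$ based at $p$ has finitely many *sources* and *sinks*, each located at a point of $M$. The multiset of source locations equals $jp$ plus the multiset of sink locations. There is a length $\ell(s,t)\in[0,\infty]$ from every source or point $s$ to every sink or point $t$. We require that:

- each length is at least the distance between the two locations, with equality between two points;
- $\ell(s,x)\le\ell(s,y)+d(y,x)$ and $\ell(x,t)\le d(x,y)+\ell(y,t)$ for all points $x,y$.

For $|X|=|Y|+j\le k$, let $T_\tau(Y,X)$ be the minimum length of a perfect matching from the sources and $Y$ to the sinks and $X$. The points of $Y$ represent additional offline servers. The *work function* of $\tau$ is $v_\tau=T_\tau(\emptyset,\cdot)$, and is required to be finite. The function $T_\tau$ is 1-Lipschitz in each argument.

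The *trivial scheme* has $j$ sources at $p$, no sinks, and lengths equal to distances, so $T(Y,X)=D(jp+Y,X)$. We use four operations. To *connect* a source $s$ to a sink $t$ means to give the pair the length $\min_x\{\ell(s,x)+\ell(x,t)\}$. Lengths between points and a newly created source or sink are distances. Unspecified lengths are infinite.

**Request.** For $|P|\le j$, form $\tau\langle P\rangle$ by adding a sink and a source at each element of $P$ and connecting the old sources to the new sinks. Then
$$T_{\tau\langle P\rangle}(Y,X)=\min_{X'\supseteq P}\{T_\tau(Y,X')+D(X',X)\}.\tag{1}$$

**Concatenation.** Let $\tau'$ have order $j$ and base $q$. Form $\tau\circ\tau'$ from the disjoint union by adding $j$ sinks at $q$. Connect the sources of $\tau$ to these sinks and to the sinks of $\tau'$. Then
$$T_{\tau\circ\tau'}(Y,X)=\min_{Y'}\{T_\tau(Y,jq+Y')+T_{\tau'}(Y',X)\}.\tag{2}$$

**Grafting.** Let $P=\sum_{a=1}^m j_ap_a$ with distinct $p_a$, and let $\tau^a$ have order $j_a$ and base $p_a$. Call the new sources of $\tau\langle P\rangle$ *spares*. To $\tau\langle P\rangle$ add each $\tau^a$, together with $j_a$ *return sinks* at $p_a$. Then:

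- connect all sources of $\tau\langle P\rangle$, except the spares at $p_a$, to the sinks of $\tau^a$;
- connect all sources of $\tau\langle P\rangle$ and $\tau^a$ to the return sinks at $p_a$.

The resulting scheme $\tau^*$ satisfies
$$T_{\tau^*}(Y,X)=\min\Big\{T_\tau(Y,P+Z)+D(Y_0,X_0)+\sum_{a=1}^mT_{\tau^a}(Y_a,X_a+n_ap_a)\Big\}.\tag{3}$$
The minimum ranges over $Z$, integers $0\le n_a\le j_a$, and splittings
$$X=\sum_{a=0}^mX_a,\qquad Z+\sum_{a=1}^mn_ap_a=\sum_{a=0}^mY_a,$$
in which none of the $n_a$ spares at $p_a$ is put in $Y_a$. Thus $n_a$ offline servers may leave cluster $a$ and help elsewhere, provided that $\tau^a$ returns $n_a$ servers to $p_a$.

**Thinning.** To thin to a set $S$, replace the lengths to and from each point $x$ by
$$\min_{y\in S}\{\ell(s,y)+d(y,x)\}\quad\text{and}\quad\min_{y\in S}\{d(x,y)+\ell(y,t)\},$$
for every source $s$ and sink $t$. Call $S$ a *support* if this changes nothing. If every point of an existing support is within $r$ of $S$, thinning increases $T$ by at most $4kr$.

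The algorithm never stores the sources and sinks. It stores only a support $S$ and the table of $T_\tau(Y,X)$ for multisets $Y,X$ drawn from $S$.

For $0\le n\le j$, define
$$\Delta_n(q)=\max_X\{v_{\tau\langle nq\rangle}(X)-v_\tau(X)\}.$$
This is nondecreasing in $n$. The quantity $\Delta_1$ is the extended cost of [17], and is 2-Lipschitz in $q$. Small values of $\Delta_n$ allow us to route offline solutions through prescribed points, even when additional servers are present.

**Lemma 1.** *Let $P=\sum_aj_ap_a$ have at most $k$ distinct points, with $\Delta_{j_a}(p_a)\le\theta$ and $d(p_a,p_b)>\theta$ for $a\ne b$. Then $|P|\le j$. Moreover, for all $Y,X$ there is $X'\supseteq P$, made of points of $X$ and $P$, such that*
$$T_\tau(Y,X')+D(X',X)\le T_\tau(Y,X)+k^2\theta.$$

**Proof.** See Appendix A. ∎

The next theorem provides the potential, which is used only in the analysis. Parts (a) and (b) adapt [3]. Part (d) makes the recursion possible.

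**Theorem 2.** *One can assign a real number $\Psi(\tau)$ to every scheme so that the following hold, where $j$ is the order of $\tau$.*

*(a) The trivial scheme has $\Psi=0$, and $\Psi(\tau)\le(j+1)v_\tau(X)$ for all $X$.*

*(b) Requests and thinning do not decrease $\Psi$. For a single point $r$, $\Psi(\tau\langle r\rangle)\ge\Psi(\tau)+\Delta_1(r)$.*

*(c) If $\tau'$ is based at $q$, then $\Psi(\tau\circ\tau')=(j+1)v_\tau(jq)+\Psi(\tau')$.*

*(d) In a graft, suppose that $j_a<j$ and that all locations of $\tau^a$ are within $\rho$ of $p_a$. Put $c_a=v_{\tau^a}(j_ap_a)$ and $b=2\rho+\max_ac_a$. If $\tau\langle P\rangle$ has $\Delta_{j_a+1}(p_a)\ge3b$ for every $a$, then*
$$\Psi(\tau^*)\ge\Psi(\tau)+\sum_a\Psi(\tau^a).$$

**Proof.** See Appendix B. ∎

### 3.2. The recursive procedure

An *epoch* of order $j$ based at $p$ controls $j$ servers that start at $p$. It keeps a scheme $\tau$, a configuration $C$ and a counter $G$. Initially $\tau$ is trivial, $C=jp$ and $G=0$. An epoch may eventually *close* with all its servers at one point.

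A *chain* is a sequence of epochs of the same order, each based at the closing point of its predecessor. After an epoch closes, its successor starts when the chain receives another request. The latest epoch is *current*, and the others are *past*. The whole algorithm is one chain of order $k$, whose past epochs are discarded.

An epoch serves $r$ *directly* by one step of the WFA. It moves a server $c\in C$ minimizing $v_\tau(C-c+r)+d(c,r)$ and updates $C$. It then adds $\Delta_1(r)$ to $G$ and replaces $\tau$ by $\tau\langle r\rangle$.

While $G=0$, requests at $p$ are already covered and are ignored. The first other request is served directly, which makes $G$ positive. The epoch then proceeds in *rounds*, each with two stages.

#### 3.2.1. Stage 1: selection of the clusters

If some $q\in C$ has $\Delta_j(q)\le\eta G/k^2$, move all servers to $q$, set $C=jq$, and close the epoch.

Otherwise, consider the distances between points of $C$ and the numbers $\Delta_n(q)$ for $q\in C$ and $1\le n\le j$. There are fewer than $2k^2$ of them. Hence we can choose
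$$\theta\in\{G\Gamma^{-3i}:1\le i\le2k^2\}$$
so that none lies in $(\theta,\Gamma^3\theta]$. Set $\beta=\Gamma\theta$ and $\rho=\Gamma^2\theta$.

Being within distance $\theta$ is now an equivalence relation on $C$. Choose a representative $q$ of each class and find the largest $n$ with $\Delta_n(q)\le\theta$. List the representatives with $n\ge1$ as $p_a$, and their values of $n$ as $j_a$. The closing test failed, so $j_a<j$. Furthermore,
$$\Delta_{j_a}(p_a)\le\theta,\qquad \Delta_{j_a+1}(p_a)>\Gamma\rho,\qquad d(p_a,p_b)>\Gamma\rho\quad(a\ne b).\tag{4}$$

Put $P=\sum_aj_ap_a$, which may be empty. By Lemma 1 there is $C'\supseteq P$, made of points of $C$, with
$$v_\tau(C')+D(C',C)\le v_\tau(C)+k^2\theta.$$
Move to $C'$ and set $C=C'$.

#### 3.2.2. Stage 2: service and update

For each $a$, give $j_a$ servers at $p_a$ to a new chain of order $j_a$. Let $H$ be the sum of the counters of all past and current epochs of these chains. A request within $\rho$ of $p_a$ is passed to chain $a$. The round ends in one of two ways.

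- **Completion.** If $H\ge\beta$ after a request, each current epoch returns its servers to its recorded configuration. Each chain outputs a scheme $\tau^a$ as in Section 3.3. Graft these schemes onto $\tau$, add $H$ to $G$, and record the new server positions in $C$.
- **Abortion.** If a request is farther than $\rho$ from every $p_a$, return the delegated servers to $P$ and serve the request directly.

In both cases the chains are then discarded and a new round begins.

### 3.3. Compression of a chain

Consider a chain of order $j$ inside a round with threshold $\beta$. Let its past epochs have schemes $\tau_1,\dots,\tau_n$ and counters $G_1,\dots,G_n$. Epoch $i$ goes from $q_{i-1}$ to $q_i$ and has *value* $v_{\tau_i}(jq_i)$. Although $n$ is unbounded, $\sum_iG_i<\beta$.

We seek a scale on which the path $q_0,\dots,q_n$ is nearly straight, by a pigeonhole argument familiar from coarse differentiation [18]. For $0\le h\le Q$, put $R_h=\beta Q^{-h}$. Mark epoch $i$ at level $h$ if the interval
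$$\Big(\sum_{l<i}G_l,\ \sum_{l\le i}G_l\Big]$$
contains a multiple of $R_h$. Partition the epochs into marked singletons and maximal unmarked runs. This partition $\Pi_h$ has at most $2Q^h$ pieces and refines $\Pi_{h-1}$.

A piece is *large* if its total counter exceeds $R_h$, in which case it is a single epoch. Let $N_h$ count the large pieces, and let $\lambda_h$ be the length of the polygon through the endpoints of all pieces.

The *summary* $\hat\tau_h$ concatenates the pieces after replacing each small piece by a *link*. Suppose the piece goes from $q$ to $q'$ and has total value $c$. Its link is the trivial scheme at $q$ with one more source and one more sink at $q$, joined by the length
$$e=c-j\,d(q,q').$$
Appendix C shows that $e\ge0$. The link charges $e$ unless an additional server visits $q$. Describing a region by costs that depend on its number of servers is an idea also used in [19].

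For $1\le h\le Q$, define
$$\mathcal E_h=k\,(16\beta/Q+8R_hN_h+\lambda_h-\lambda_{h-1}).$$

**Lemma 2.** *Suppose the servers travel at most $2G_i$ in epoch $i$. Then $v_{\hat\tau_h}(jq_n)$ is the sum of the values of the past epochs, and*
$$T_{\hat\tau_h}(Y,jq_n+Y')\le T_{\tau_1\circ\dots\circ\tau_n}(Y,jq_n+Y')+\mathcal E_h.$$
*Moreover, $\min_h\mathcal E_h\le\eta\beta/k$.*

**Proof.** See Appendix C. ∎

The chain builds all $Q$ summaries incrementally. For an unfinished run it needs only the starting point, total value and total movement. Its output is the summary with least $\mathcal E_h$, concatenated with the scheme of the current epoch. If there are no past epochs, it outputs the current scheme.

### 3.4. Control of the support

We use the binary merging schedule of Bentley and Saxe [20]. Suppose a scheme is built in steps corresponding to consecutive periods of time. In period $i$ the servers travel $w_i$, and step $i$ adds only support points visited in that period.

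After step $t$, let $2^l$ be the largest power of two dividing $t$. Consider the last $2^l$ steps, with total movement $w$. Among their surviving points, keep a maximal subset with pairwise distances greater than $\delta w$. Then thin the scheme to the set of all surviving points.

**Lemma 3.** *Over at most $n_*$ steps, the support after each step has at most $N=t_*(k+1/\delta)$ points. The increases in $T$ caused by thinning sum to at most $(\eta/4)\sum_iw_i$.*

**Proof.** See Appendix C. ∎

Each summary uses this rule, with one step per piece. Each epoch uses it in *phases*, starting after its first direct service. The first step of a phase consists of the entire earlier history of the epoch, and each later step is a round. A phase ends with the first round after which $G$ has at least doubled. Appendix D shows that a phase has at most $n_*$ steps.

## 4. Computational complexity

The active epochs form a tree. The children of an epoch of order $j$ have orders below $j$ that sum to at most $j$. By induction, the tree has at most $2k-1$ nodes.

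Each node accounts for at most $Q+1$ tables, each on at most $N$ points. Up to logarithmic factors in $k/\varepsilon$, we have $Q=O(k^5/\varepsilon)$ and $N=O(k^{14}/\varepsilon^3)$. Thus $O(kQN)=\mathrm{poly}(k/\varepsilon)$ points are stored. Between a graft and the next thinning, a support has $O(kN)$ points. Every table therefore has $(k/\varepsilon)^{O(k)}$ entries.

A table on a support $S$ determines all other values through
$$T(Y,X)=\min\{D(Y_1,Y')+T(Y',X')+D(X',X_1)+D(Y_2,X_2)\},$$
where $Y=Y_1+Y_2$, $X=X_1+X_2$, and $Y',X'$ are drawn from $S$. In particular, the maximum defining $\Delta_n(q)$ is attained on $S$.

For a request, concatenation or graft, the old supports and the locations of the newly created sources and sinks form a support. By the triangle inequality, the intermediate points in (1)–(3) can be restricted to this set when its table is computed. Each operation therefore takes $(k/\varepsilon)^{O(k)}$ time by enumeration. Marks are found by binary search.

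A request descends one path of the tree and ends at most one round at each level. It causes $\mathrm{poly}(k/\varepsilon)$ table operations, which proves the resource bounds of Theorem 1. Table 1 gives a comparison.

**Table 1.** Deterministic algorithms for general metric spaces.

| Algorithm | Servers | Ratio | Time per request and memory |
|---|---|---|---|
| Chrobak–Larmore [5] | 2 | 4 | constant |
| Teia (see [6]) | 3 | 157 | constant |
| WFA [3] | any $k$ | $k$ | grow with the history |
| Theorem 1 | any $k$ | $k+\varepsilon$ | $(k/\varepsilon)^{O(k)}$ |

## 5. Conclusions

We have shown that the optimal deterministic ratio $k$ can be approached on every metric space with a state of fixed size. For each fixed $k$, the time and memory are polynomial in $1/\varepsilon$.

The result is stated for unit-cost real arithmetic, and its constants are far from practical. It leaves open whether ratio exactly $k$ is attainable with bounded memory, and whether the time and memory can also be made polynomial in $k$.

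## References

[1] M. Manasse, L. McGeoch, D. Sleator, Competitive algorithms for server problems, J. Algorithms 11 (1990).

[2] E. Koutsoupias, C. Papadimitriou, On the k-server conjecture, J. ACM 42 (1995).

[3] C. Coester, E. Koutsoupias, M. Zbysiński, The k-server conjecture is true, arXiv:2609.15979 (2026).

[4] S. Irani, R. Rubinfeld, A competitive 2-server algorithm, Inform. Process. Lett. 39 (1991).

[5] M. Chrobak, L. Larmore, On fast algorithms for two servers, J. Algorithms 12 (1991).

[6] L. Larmore, J. Oravec, T-theory applications to online algorithms for the server problem, arXiv:cs/0611088 (2006).

[7] J. Kleinberg, A lower bound for two-server balancing algorithms, Inform. Process. Lett. 52 (1994).

[8] W. Bein, L. Larmore, Trackless online algorithms for the server problem, Inform. Process. Lett. 74 (2000).

[9] M. Chrobak, H. Karloff, T. Payne, S. Vishwanathan, New results on server problems, SIAM J. Discrete Math. 4 (1991).

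[10] M. Chrobak, L. Larmore, An optimal on-line algorithm for k servers on trees, SIAM J. Comput. 20 (1991).

[11] A. Baumgartner, T. Rudec, R. Manger, The design and analysis of a modified work function algorithm for solving the on-line k-server problem, Computing and Informatics 29 (2010).

[12] L. Colussi, Work function algorithm can forget history without losing competitiveness, arXiv:1203.4920 (2012).

[13] T. Mömke, A competitive ratio approximation scheme for the k-server problem in fixed finite metrics, arXiv:1303.2963 (2013).

[14] Y. Bartal, E. Grove, The harmonic k-server algorithm is competitive, J. ACM 47 (2000).

[15] C. Coester, R. Cosson, Randomized k-server in polynomial time, arXiv:2605.01497 (2026).

[16] OpenAI, Uniform computation of the squared-logarithmic k-server bound, preprint, github.com/openai/math (2026).

[17] M. Chrobak, L. Larmore, The server problem and on-line games, in: On-line Algorithms, DIMACS Series 7 (1992).

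[18] A. Eskin, D. Fisher, K. Whyte, Coarse differentiation of quasi-isometries I, Ann. of Math. 176 (2012).

[19] A. Coté, A. Meyerson, L. Poplawski, Randomized k-server on hierarchical binary trees, STOC (2008).

[20] J. Bentley, J. Saxe, Decomposable searching problems I: Static-to-dynamic transformation, J. Algorithms 1 (1980).

## Appendix A. Proof of Lemma 1

We use an alternating path argument of the kind underlying quasiconvexity in [2]. Suppose $X$ has fewer than $j_a$ copies of $q=p_a$. Put
$$\phi(Z)=v_\tau(Z)-\sum_{y\in Z}d(q,y).$$
Applying $\Delta_{j_a}(q)\le\theta$ to a minimizer of $\phi$ gives $Z\supseteq j_aq$ with $\phi(Z)\le\min\phi+\theta$.

Overlay optimal matchings for $T_\tau(Y,X)$ and $v_\tau(Z)$, identifying the common copies of points in $X$ and $Z$. Follow the alternating path from a copy of $q$ in $Z\setminus X$. It reaches the source side only along edges of the second matching, so it never reaches $Y$. It therefore ends at some $x\in X\setminus Z$, and $x\ne q$. Switching along the path gives
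$$T_\tau(Y,X-x+q)+v_\tau(Z-q+x)\le T_\tau(Y,X)+v_\tau(Z).$$
Since $\phi(Z-q+x)\ge\phi(Z)-\theta$, we obtain
$$T_\tau(Y,X-x+q)+d(q,x)\le T_\tau(Y,X)+\theta.\tag{A.1}$$

If removing $x$ increases the shortage at another point $p_b$, repeat with $q=p_b$. Each such transfer strictly decreases $T_\tau$, because distinct points of $P$ are more than $\theta$ apart. The configurations encountered have the form $X+p_a-p_b$, so no index recurs. After at most $k$ applications of (A.1), the total shortage has fallen by one.

Continuing yields a configuration containing $P$. Taking $Y=\emptyset$ shows that $|P|\le j$. At most $k^2$ applications are therefore needed, and summing (A.1) proves the lemma. ∎

## Appendix B. Proof of Theorem 2

### B.1. Lattices

Let $\mathbb K$ be the fraction field of finite sums $\sum_\alpha c_\alpha z^\alpha$, with real exponents and coefficients in $\mathbb Q(\xi_1,\xi_2,\dots)$. Let $\nu$ be the valuation given by the least exponent, let $\mathcal O=\{f:\nu(f)\ge0\}$, and put $z^\infty=0$.

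A *lattice* is a finitely generated $\mathcal O$-submodule that spans its vector space. It has a basis. Given a volume form, let $\mu(L)$ be the valuation of the determinant of such a basis. For $L\subseteq L'$, put $[L':L]=\mu(L)-\mu(L')\ge0$. We use the following standard facts.

- **(L1)** For a subspace $R$, the module $L\cap R$ is a direct summand of $L$. With compatible volume forms, $\mu(L)=\mu(L\cap R)+\mu(\bar L)$, where $\bar L$ is the image modulo $R$.
- **(L2)** If $L\subseteq L'$, there are a basis $f_i$ of $L$ and numbers $e_i\ge0$ such that the $z^{-e_i}f_i$ form a basis of $L'$.
- **(L3)** If $\varphi$ is linear and $\varphi(L)$ lies in a lattice $\Lambda$, then $[\Lambda+\varphi(L'):\Lambda]\le[L':L]$. This follows from (L2) by adding one generator at a time.
- **(L4)** For a $j\times j$ matrix $B$, $\det\operatorname{Sym}^2B=(\det B)^{j+1}$.

A *system* in a $j$-dimensional space $E$ is a family of lattices $(L_x)_{x\in M}$ with $z^{d(x,y)}L_x\subseteq L_y$. It *represents* the function
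$$w(x_1+\dots+x_j)=\min\{\nu\det(g_1,\dots,g_j):g_i\in L_{x_i}\}.$$
Define
$$J_x=\sum_yz^{-d(x,y)}L_y,\qquad \Lambda=\sum_xL_xJ_x\subseteq\operatorname{Sym}^2E.$$
The family $(J_x)$ is also a system. If $\Delta=\Delta_1(q)$ is computed from $w$, then
$$L_q\subseteq z^{\Delta}J_q.\tag{B.1}$$
To see this, choose $X$ attaining $\Delta$ and a basis $g_i\in L_{x_i}$ attaining $w(X)$. For $f=\sum_i\alpha_ig_i\in L_q$, Cramer's rule gives
$$\nu(\alpha_i)\ge w(X-x_i+q)-w(X)\ge\Delta-d(q,x_i).$$

### B.2. The potential and parts (a)–(c)

Give each source $s$ of $\tau$ a coordinate vector $\mathbf e_s$. Give each sink $t$ the vector
$$\mathbf n_t=\sum_s\xi_{s,t}z^{\ell(s,t)}\mathbf e_s,$$
using distinct indeterminates. Let $E$ be the quotient by all the $\mathbf n_t$, with volume form $\det((\mathbf n_t)_t,\cdot)$. Put
$$L_x=\sum_s\mathcal O z^{\ell(s,x)}\mathbf e_s\subseteq E.$$
Distinct matchings contribute distinct monomials to a determinant, so they cannot cancel. Hence the $\mathbf n_t$ are independent, and by multilinearity this system represents $v_\tau$. Define $\Psi(\tau)=\mu(\Lambda)$.

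**Part (a).** For the trivial scheme, $\Lambda$ is the standard lattice. In general, if the $g_i$ attain $v_\tau(X)$, their pairwise products lie in $\Lambda$. Now apply (L4).

**Part (b).** Thinning keeps $E$ and shrinks each $L_x$, so it cannot decrease $\Psi$.

For a request, list $P$ with repetitions as $p_1,\dots,p_n$. The new sinks give independent vectors $\mathbf n_i\in L_{p_i}$. Let $R$ be their span, and use bars for images modulo $R$. If $f_i$ are the new sources, the new system is
$$\bar L_x\oplus\bigoplus_i\mathcal Oz^{d(p_i,x)}f_i.\tag{B.2}$$
By the triangle inequality, its quadratic lattice is
$$\bigoplus_{i\le l}\mathcal Oz^{-d(p_i,p_l)}f_if_l\ \oplus\ \bigoplus_if_i\bar J_{p_i}\ \oplus\ \bar\Lambda.$$

The old lattice $\Lambda$ contains $z^{-d(p_i,p_l)}\mathbf n_i\mathbf n_l$ and $\mathbf n_iJ_{p_i}$, and maps onto $\bar\Lambda$. Applying (L1) to $\operatorname{Sym}^2R\subseteq RE\subseteq\operatorname{Sym}^2E$ shows that $\Psi$ does not decrease. For a single request $r$, (B.1) shows that $\Lambda$ even contains $z^{-\Delta_1(r)}\mathbf n_1^2$. This gives the stated gain.

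**Part (c).** The sinks of $\tau$ and the $j$ added sinks give a square system on the sources of $\tau$. Its determinant has valuation $v_\tau(jq)$. These sources vanish in the quotient, leaving the system of $\tau'$ with its volume form multiplied by that determinant. Apply (L4).

### B.3. Part (d)

In this subsection, $\kappa$ denotes the order of $\tau$, and $E,L,J,\Lambda$ belong to $\tau\langle P\rangle$. Fix $a$, and abbreviate $p=p_a$, $j=j_a$ and $c=c_a$. Write $q_s,q_t$ for the locations of a source and a sink.

**Step 1: the gap.** Let $U$ be the span of the spares at $p$, and let $U_0$ be their $\mathcal O$-span. By (B.2), the other sources span a complement $E'$ with
$$L_x=z^{d(p,x)}U_0\oplus(L_x\cap E').$$
In particular, $J_p\cap U=U_0$. Put $\Omega=L_p\cap E'$.

Let $u$ be the function represented by $(L_x\cap E')$. Then
$$v_{\tau\langle P\rangle}(X)=\min_{X=X_1+X_2}\{D(jp,X_1)+u(X_2)\}.$$
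Thus $\Delta_1(p)$ for $u$ is at least $\Delta_{j+1}(p)$ for $\tau\langle P\rangle$, which is at least $3b$. By (B.1),
$$z^{-3b}\,\Omega L_p\subseteq\Lambda.\tag{B.3}$$

**Step 2: the new generators.** The sinks of $\tau^a$ and its return sinks give a square system on the sources of $\tau^a$, with determinant of valuation $c$. This system involves no sources of another $\tau^{a'}$. Solving these systems identifies the space of the graft with $E$, and shifts the valuation of its volume form by $\sum_ac_a$.

Each source $s$ of $\tau^a$ becomes a vector $y_s=u_s+\omega_s$, with $u_s\in U$ and $\omega_s\in E'$. The term from $E$ in the equation of sink $t$ lies in $L_{q_t}\subseteq z^{-\rho}L_p$. All cofactors have nonnegative valuation. Hence
$$y_s\in z^{-c-\rho}L_p,\qquad z^{\ell(s,x)}y_s\in z^{-b}L_x.\tag{B.4}$$

The spares at $p$ are not connected to the sinks of $\tau^a$. Consequently, the $u_s$ satisfy the sink equations of $\tau^a$, and $\mathbf e_s\mapsto u_s$ defines a linear map from the space of $\tau^a$ to $U$.

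Write $L^a,J^a,\Lambda^a$ for the lattices of $\tau^a$. The return sinks supply $j$ vectors of $L^a_p$ whose determinant has valuation $c=\mu(L^a_p)$. These vectors form a basis of $L^a_p$. The return equations map them to combinations of the spares at $p$ with distinct indeterminate coefficients, which form a basis of $U_0$. We may therefore identify the space of $\tau^a$ with $U$ so that
$$L^a_p=U_0,\qquad[\Lambda^a:U_0U_0]=(j+1)c-\Psi(\tau^a).\tag{B.5}$$

The system of the graft is obtained from $L$ by adding the generators $z^{\ell(s,x)}y_s$. Add them one cluster at a time. Let $L^+$ be the system before cluster $a$ is added, and $L^{++}$ the system afterwards. By (B.4), $L_x\subseteq L_x^+\subseteq z^{-b}L_x$. We will prove
$$[\Lambda^{++}:\Lambda^+]\le(\kappa+1)c-\Psi(\tau^a).\tag{B.6}$$
Summing (B.6), and using the volume shift and part (b), then proves (d).

**Step 3: splitting the new products.** Put $V=J_p^+\cap U$, so that $U_0\subseteq V\subseteq z^{-b}U_0$. By (L1), there is a complement $F$ of $U$ with $J_p^+=V\oplus(J_p^+\cap F)$. Let $B_x$ be the projection of $J_x^+$ to $F$ along $U$. Then $(B_x)$ is a system, and the projection of $J_x^+$ to $U$ lies in $z^{-d(p,x)}V$.

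In $E\otimes F$, define
$$\mathcal N=\sum_{d(p,x)\le\rho}L_x\otimes B_x,\qquad \mathcal N'=\mathcal N+\sum_sy_s\otimes B_{q_s}.$$
Let $\pi:E\otimes F\to\operatorname{Sym}^2E$ be multiplication. We claim that
$$\pi(\mathcal N)+U_0V\subseteq\Lambda^+,\qquad \Lambda^{++}\subseteq\Lambda^++\pi(\mathcal N')+\Lambda^a+J_p^aV.\tag{B.7}$$

For the first inclusion, note that $U_0V\subseteq L_pJ_p^+$. If $d(p,x)\le\rho$, then (B.3) gives
$$L_xB_x\subseteq L_xJ_x^++(U_0+z^{-2\rho}\Omega)V\subseteq\Lambda^+.$$

For the second inclusion, there are two kinds of new generators.

- Consider $z^{\ell(s,x)}y_sg$ with $g\in J_x^+$. The $F$-component of $g$ contributes an element of $y_sB_{q_s}$. The $U$-component contributes an element of $J_p^aV+z^{-\rho}\omega_sV$. The last term lies in $\Lambda$ by (B.3) and (B.4).
- Consider $z^{\ell(s,x)+\ell(s',x')-d(x,x')}y_sy_{s'}$. The exponent is at least $-2\rho$. The term with $u_su_{s'}$ lies in $\Lambda^a$, and the remaining terms lie in $z^{-3b}\Omega L_p\subseteq\Lambda$.

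This proves (B.7). By (L3),
$$[\Lambda^{++}:\Lambda^+]\le[\mathcal N':\mathcal N]+[\Lambda^a+J_p^aV:U_0V].\tag{B.8}$$

**Step 4: the first index.** Before imposing the sink equations of cluster $a$, consider the lattice
$$\mathcal N\oplus\bigoplus_s\mathbf e_s\otimes B_{q_s}.$$
It contains $\mathbf n_t\otimes B_{q_t}$ for each sink $t$ of the cluster, including the return sinks. Its image after imposing the equations is $\mathcal N'$. The valuation of the quotient volume form is shifted by $c\dim F$. Hence (L1) gives
$$\mu(\mathcal N)+\sum_s\mu(B_{q_s})\le\sum_t\mu(B_{q_t})+\mu(\mathcal N')+c\dim F.$$
The two multisets of locations agree, so the sums cancel. Therefore
$$[\mathcal N':\mathcal N]\le(\kappa-j)c.\tag{B.9}$$

**Step 5: the second index.** Choose a basis $f_l$ of $U_0$ such that the $z^{-e_l}f_l$ form a basis of $V$, with $0=e_0\le e_1\le\dots\le e_j$. Then
$$[U_0V:U_0U_0]=\sum_l l\,e_l.$$

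Put $V_i=\bigoplus_l\mathcal Oz^{-\min(e_l,e_i)}f_l$. The lattice $J_p^aV_i$ is obtained from $J_p^aV_{i-1}$ by adjoining $z^{-(e_i-e_{i-1})}$ times a submodule. This submodule spans $U\cdot\operatorname{span}(f_i,\dots,f_j)$, which has dimension $\sum_{l\ge i}l$. Since $J_p^aU_0\subseteq\Lambda^a$, (L3) yields
$$[\Lambda^a+J_p^aV:\Lambda^a]\le\sum_i(e_i-e_{i-1})\sum_{l\ge i}l=[U_0V:U_0U_0].$$
By additivity of indices,
$$[\Lambda^a+J_p^aV:U_0V]\le[\Lambda^a:U_0U_0].$$
Together with (B.5), (B.8) and (B.9), this proves (B.6). ∎

## Appendix C. Proofs of Lemmas 2 and 3

### C.1. Proof of Lemma 2

In any scheme, pair each sink with a source at the same location, leaving $j$ unpaired *base sources*. A matching for $T(Y,X)$ then decomposes into cycles and paths from $jp+Y$ to $X$. Thus $T(Y,X)\ge D(jp+Y,X)$, which shows that link lengths are nonnegative. A link has the same value as its piece, and values add by (2). This proves the first assertion.

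A *stretch* is a maximal run of small pieces of $\Pi_h$ inside one piece of $\Pi_{h-1}$. Fix a stretch with endpoints $x_0,\dots,x_m$ and link lengths $e_1,\dots,e_m$. Its *defect* is
$$\zeta=\sum_id(x_{i-1},x_i)-d(x_0,x_m).$$
By construction, every location in an epoch's scheme is visited by its servers. The endpoints and locations of a small piece therefore have diameter at most $2R_h$. We show that replacing the stretch by links increases each value $T(Y,jx_m+Y')$ by at most $k(8R_h+\zeta)$.

Use (2) to write a solution as a sequence of matchings, and join their paths into at most $k$ trajectories. Call a trajectory *active* when it is at a base source, at a sink, or at one of the $j$ final positions of a piece. Suppose its first and last active positions are $y$ in piece $a$ and $y'$ in piece $b$. We say that it *escorts* pieces $a,\dots,b$.

Each piece has at least $j$ escorts. Let $I$ be the set of pieces with exactly $j$. In a piece $i\in I$, all other paths are direct edges between points. After removing them, the remaining matching costs at least the value of the piece, which is $j\,d(x_{i-1},x_i)+e_i$.

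Put $\phi=d(x_0,\cdot)$. The length of a path is at least the increase of $\phi$ along it. The portions of the trajectories between their first and last active positions, together with all cycles, thus cost at least
$$\sum_{\text{active trajectories}}\big(\phi(y')-\phi(y)\big)+\sum_{i\in I}e_i.$$

Replace each such portion by the route $y,x_{a-1},x_a,\dots,x_b,y'$. The triangle inequality gives
$$\sum_{i=a}^bd(x_{i-1},x_i)\le\phi(x_b)-\phi(x_{a-1})+\zeta.$$
The new route therefore has length at most $\phi(y')-\phi(y)+8R_h+\zeta$. These routes give a solution for the links that pays $e_i$ only when $i\in I$, since otherwise an extra escort feeds the link's sink. This proves the bound for one stretch.

There are at most $2Q^{h-1}+N_h$ stretches, and their defects sum to at most $\lambda_h-\lambda_{h-1}$. By (2), the total error is at most $\mathcal E_h$. Finally,
$$\sum_hR_hN_h=\sum_i\sum_{h:R_h<G_i}R_h\le2\beta,\qquad\lambda_Q\le2\beta.$$
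Hence $\sum_{h=1}^Q\mathcal E_h\le34k\beta$, and the least term is at most $\eta\beta/k$. ∎

### C.2. Proof of Lemma 3

The points of a block with movement $w$ lie on at most $k$ walks of total length $w$. A subset with pairwise distances greater than $\delta w$ has at most $k+1/\delta$ points. The surviving points belong to at most $t_*$ blocks, one for each nonzero binary digit of the step number.

Thinning a block increases $T$ by at most $4k\delta w$. Each step belongs to at most $t_*$ blocks, and $4k\delta t_*=\eta/4$. ∎

## Appendix D. Proof of Theorem 1

Put $\varepsilon_j=7j\eta$ and $\chi=(k+1)(\varepsilon_k+\eta)$. Then $\chi\le12k^2\eta\le0.12$.

For an epoch of order $j$ based at $p$, let $\sigma$ be the requests it has received. Let $A$ be the total movement of its servers, including delegated movement, plus the cost of returning them to $C$. We prove that after every request, and at the end of every round,
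$$G\le\Psi(\tau),\tag{D.1}$$
$$A+v_\tau(C)\le(1+\varepsilon_j)G,\tag{D.2}$$
$$T_\tau(Y,X)\le D(jp+Y,X')+(1+\eta)W_\sigma(X',X)+\varepsilon_jG\quad\text{for all }Y,X',X.\tag{D.3}$$

The proof is by induction on $j$, and within an epoch by induction on time. The statements hold initially, and an epoch of order one has no subordinate chains. Two consequences will be useful:
$$A\le2G,\qquad G\le2k\min_XW_\sigma(jp,X).\tag{D.4}$$
The second follows from (D.1), Theorem 2(a) and (D.3), because $(k+1)(1+\eta)/(1-\chi)\le2k$.

### D.1. From epochs to chains

Suppose the invariants hold for epochs of order $i$. For a chain of such epochs, sum their counters and their values of $A$, concatenate their schemes, and take $C$ from the current epoch. Then (D.1) follows from Theorem 2(a) and (c), and (D.2) follows from (2).

If an epoch closes at $q$, Lemma 1 shows that for every $Y,X$ there is $Y'$ with
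$$T_\tau(Y,iq+Y')+D(iq+Y',X)\le T_\tau(Y,X)+\eta G.$$
Apply this at each junction, with $X$ the configuration of an offline solution at that time. The distance term on the left pays for the distance term in (D.3) for the next epoch. The chain therefore satisfies (D.3) with $\varepsilon_i+\eta$ in place of $\varepsilon_i$.

Now consider the output $\tau^a$ of a chain inside an epoch of order $j$. Let $H_a,A_a,C_a,\sigma_a$ be its counter, cost, configuration and requests. Lemma 2 preserves the total value of the past epochs. Thinning can only increase it, and by Lemma 3 adds at most $\eta H_a$ to any table entry. Consequently,
$$H_a\le\Psi(\tau^a),\qquad A_a+v_{\tau^a}(C_a)\le(1+\varepsilon_{j-1}+\eta)H_a,\tag{D.5}$$
$$T_{\tau^a}(Y,X)\le D(j_ap_a+Y,X')+(1+\eta)W_{\sigma_a}(X',X)+(\varepsilon_{j-1}+2\eta)H_a+\eta\beta/k.\tag{D.6}$$

### D.2. Completed rounds

**Size of the round.** Just before the last request, $H<\beta$. Consider the subordinate epoch that receives this request. It served its earlier requests at cost at most $2\beta$, and each of its servers is within $2\rho$ of the new request. By (D.4), its counter becomes at most $2k(2\beta+2\rho)\le6k\rho$. Thus
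$$\beta\le H\le7k\rho.$$
Also, $c_a=v_{\tau^a}(j_ap_a)\le v_{\tau^a}(C_a)+A_a\le2H_a$. Hence $\sum_ac_a\le14k\rho$, and $b\le15k\rho$ in Theorem 2(d).

**Invariant (D.1).** By Lemma 1, $v_\tau\le v_{\tau\langle P\rangle}\le v_\tau+k^2\theta$. By (4), the scheme $\tau\langle P\rangle$ therefore has
$$\Delta_{j_a+1}(p_a)\ge\Gamma\rho-k^2\theta\ge45k\rho\ge3b.$$
Every location of $\tau^a$ is $p_a$ or a request passed to its chain, so it is within $\rho$ of $p_a$. Theorem 2(d) and (D.5) show that $\Psi$ increases by at least $H$.

**Invariant (D.2).** Taking every $n_a=0$ in (3) gives
$$v_{\tau^*}\Big(C-P+\sum_aC_a\Big)\le v_\tau(C)+\sum_av_{\tau^a}(C_a).$$
Stage 1 increases $A+v_\tau(C)$ by at most $k^2\theta\le\eta\beta$. By (D.5), the whole round increases it by at most
$$(1+\varepsilon_{j-1}+2\eta)H.\tag{D.7}$$

**Invariant (D.3).** Let $\sigma'$ be the requests of the round. We claim that for all $Y,X',X$,
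$$T_{\tau^*}(Y,X)\le T_\tau(Y,X')+(1+\eta)W_{\sigma'}(X',X)+(\varepsilon_{j-1}+4\eta)H.\tag{D.8}$$
By Lemma 1, choose $Z$ with
$$T_\tau(Y,P+Z)+D(P+Z,X')\le T_\tau(Y,X')+\eta\beta.$$

First suppose that $W_{\sigma'}(X',X)\ge(\Gamma-2)\rho$. In (3), take $n_a=j_a$ and $Y_a=X_a=\emptyset$ for all $a\ge1$. The cost is at most
$$T_\tau(Y,P+Z)+D(P+Z,X')+W_{\sigma'}(X',X)+\sum_ac_a.$$
Since $14k\rho\le\eta(\Gamma-2)\rho$, this proves (D.8) in the first case.

Otherwise, (4) implies that no server of an optimal solution for $W_{\sigma'}(X',X)$ serves two clusters. Precede that solution by an optimal matching from $P+Z$ to $X'$. For each cluster $a$, define the following.

- Let $X'_a$ and $X_a$ be the positions, in $X'$ and $X$, of the servers that serve it.
- Let $n_a$ count those of the $j_a$ servers of $P$ at $p_a$ that do not serve it.
- Let $Y_a$ be the starting positions of its servers that are not among these $j_a$.

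Servers that serve no request form $Y_0$ and $X_0$. This is an admissible choice in (3). Apply (D.6) to $T_{\tau^a}(Y_a,X_a+n_ap_a)$ with intermediate configuration $X'_a+n_ap_a$, leaving the $n_a$ added servers stationary. Summing over $a$ proves (D.8).

### D.3. Direct service and other rounds

Direct service preserves (D.1) by Theorem 2(b). By (1), it adds no error to (D.3) and increases $A+v_\tau(C)$ by at most $\Delta_1(r)$.

In an aborted or unfinished round, the delegated requests are absent from $\tau$. This does not harm (D.3). The delegated servers travel at most $2\beta$, and returning them costs at most as much again. Including Stage 1, the additional increase of $A+v_\tau(C)$ is at most $5\beta$.

For the one unfinished round, $5\beta\le\eta G$. If the epoch has closed instead, its closing move contributes at most $\eta G$.

Now let $r$ abort a round. If $r$ is within $\rho$ of a class representative $q$ that is not in $P$, then
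$$\Delta_1(r)\ge\Delta_1(q)-2\rho\ge\rho.$$
Otherwise, $r$ is at distance at least $\rho-\theta$ from every point of $C$. In either case, $\Delta_1(r)$ plus the cost of the direct move is at least $\rho/2$. The error $5\beta$ is at most $\eta$ times this sum.

### D.4. Thinning and the end of the induction

Consider a phase that begins with counter $G_0$. By the preceding subsections, each of its rounds increases $G+A$ by at least $\beta\ge G_0\Gamma^{-6k^2}$. Before its latest round, $G+A\le3G<6G_0$. The phase therefore has at most $6\Gamma^{6k^2}+2\le n_*$ steps, and Lemma 3 applies.

At the end of each earlier phase, $A\le2G$, and the counters at these times grow by factors of at least two. The total thinning error of the epoch is thus at most $(\eta/4)(4G+A)$. Thinning preserves (D.1) by Theorem 2(b).

Combining this with (D.7) and Section D.3 gives
$$A+v_\tau(C)\le(1+\varepsilon_{j-1}+4\eta)G+\tfrac54\eta A.$$
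Since $1+\varepsilon_{j-1}+4\eta\le(1-\frac54\eta)(1+\varepsilon_j)$, this proves (D.2).

In particular $A\le2G$, so the thinning error is at most $2\eta G$. Compose (D.8) over the rounds along an optimal offline solution. The total additive error is at most $(\varepsilon_{j-1}+6\eta)G$, which proves (D.3).

### D.5. The competitive ratio

Apply the first part of Section D.1 to the top chain. Let $H$ be its total counter, $A$ its total cost, and $v$ the work function of its concatenated schemes. Put $W^*=\min_XW_\sigma(kp,X)$. Then
$$\frac{H}{k+1}\le\min_Xv(X)\le(1+\eta)W^*+(\varepsilon_k+\eta)H,\qquad A+v(C)\le(1+\varepsilon_k)H.$$
Using $v(C)\ge H/(k+1)$ and $\eta\le\chi\le1/5$, we conclude that
$$A\le(k+\chi)\frac{H}{k+1}\le\frac{(k+\chi)(1+\eta)}{1-\chi}\,W^*\le k(1+4\chi)W^*\le(k+\varepsilon)W^*.$$
The reduction in Section 2.2 gives the cost bound of Theorem 1. ∎
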